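\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\im}{\mathsf{im}}
\newcommand{\suc}{\mathsf{suc}}
\newcommand{\St}{\mathsf{St}}
\newcommand{\Col}{\mathsf{Col}}
\newcommand{\rest}{\upharpoonright}

\begin{document}

\title{P-points after adding many random reals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If $\mathfrak{d}=\mathfrak{c}$, then there are strong \textsf{P}-points and Gruff ultrafilters after adding fewer than $\mathfrak{c}^{+\omega}$ random reals, and after adding any number of them in case $0^{\#}$ does not exist. On the other hand, it is consistent relative to large cardinals that \textsf{CH} holds and there are no \textsf{P}-points after adding $\aleph_{\omega^{2}}$ or more random reals. The first result extends a theorem of Dow and Guzm\'{a}n, and together they settle their question on \textsf{P}-points in random models.
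\end{abstract}

\section{Introduction}

Few special ultrafilters have been studied as much as the \textsf{P}-points. They are easy to build under the Continuum Hypothesis (\textsf{CH}), or just from $\mathfrak{d}=\mathfrak{c}$, but Shelah proved that \textsf{ZFC} does not provide them (see \cite{Wimmers}). Chodounsk\'{y} and Guzm\'{a}n \cite{CG} later found that they are absent from the Silver models. For the models obtained by adding random reals to a model of \textsf{CH}, the problem has been hard to decide.

Kunen \cite{KunenPoints} showed that these models have no Ramsey ultrafilters. He also observed that they do have \textsf{P}-points if the ground model is first prepared with $\omega_{1}$ Cohen reals. P. E. Cohen \cite{Cohen} claimed that no preparation is needed. His argument used objects called \emph{pathways}, and his proof that they exist turned out to have a gap (see \cite{CG} and \cite{FH}). Dow \cite{Dow} obtained a \textsf{P}-point after adding $\omega_{2}$ random reals to a model of \textsf{CH} $+\ \square_{\omega_{1}}$. The best result so far is due to Dow and Guzm\'{a}n \cite{DG}: under \textsf{CH}, adding fewer than $\aleph_{\omega}$ random reals yields strong \textsf{P}-points and Gruff ultrafilters. Their main open problem is whether the bound $\aleph_{\omega}$ can be removed.

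We solve this problem for \textsf{P}-points and strong \textsf{P}-points. Let $\mathbb{B}(\kappa)$ be the forcing that adds $\kappa$ random reals. Our first theorem weakens both hypotheses of the theorem from \cite{DG}.

\begin{theorem}\label{positive}
Assume $\mathfrak{d}=\mathfrak{c}$. Let $\kappa$ be an uncountable cardinal such that
\begin{itemize}
\item[$(\ast)_{\kappa}$] $\mu^{\aleph_{0}}=\mu^{+}$ and $\square_{\mu}$ hold for every cardinal $\mu$ of countable cofinality with $\mathfrak{c}<\mu\leq\kappa$.
\end{itemize}
Then $\mathbb{B}(\kappa)$ forces that there is a strong \textsf{P}-point and a Gruff ultrafilter.
\end{theorem}

Condition $(\ast)_{\kappa}$ is vacuous for $\kappa<\mathfrak{c}^{+\omega}$. By Jensen's Covering Theorem, it holds for every $\kappa$ if $0^{\#}$ does not exist (see \cite{Jech}). The main result of the paper is that it cannot be dropped, even under \textsf{CH}.

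\begin{theorem}\label{negative}
Assume there is a supercompact cardinal with a set of measurable cardinals of order type $\omega^{2}$ above it.\footnote{Two supercompact cardinals are more than enough. Throughout, $\omega^{2}$ is the ordinal $\omega\cdot\omega$.} Then there is a forcing extension in which \textsf{CH} holds and, for every $\kappa\geq\aleph_{\omega^{2}}$, the algebra $\mathbb{B}(\kappa)$ forces that there are no \textsf{P}-points.
\end{theorem}

Thus, modulo large cardinals, the statement ``there are \textsf{P}-points after adding any number of random reals'' is independent of \textsf{ZFC} + \textsf{CH}. By Theorem \ref{positive}, some large cardinal assumption is necessary. A random extension without \textsf{P}-points was constructed earlier by Borodulin-Nadzieja, Cancino-Manr\'{\i}quez and Morawski \cite{BCM}, but \textsf{CH} fails in their ground model. We leave two matters open: what \textsf{CH} alone implies for $\aleph_{\omega}\leq\kappa<\aleph_{\omega^{2}}$, and whether $(\ast)_{\kappa}$ is needed for Gruff ultrafilters.

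The proof of Theorem \ref{positive} joins the automorphism argument of \cite{Dow} and \cite{DG} with a simple version of the high Davies trees of D. Soukup and L. Soukup \cite{SS}. Such trees were recently applied to large Cohen models by Brian and Dow \cite{BD}. For Theorem \ref{negative} we introduce a statement about set mappings, which we call the \emph{staircase principle}. It implies that random forcing leaves no \textsf{P}-points, and it can be obtained by forcing with a Namba type partial order that lies below the supercompact cardinal.

Sections \ref{notation} and \ref{prelim} collect notation and standard facts. In Section \ref{ultra} we build ultrafilters from a pathway, and in Section \ref{forcingpath} we force one, which proves Theorem \ref{positive}. The rest of the paper can be read independently of these two sections. The staircase principle is defined and applied in Section \ref{stairs}. Sections \ref{boxes} and \ref{namba} develop the tools for its consistency, which is proved in Section \ref{forcingstairs}.

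\section{Notation}\label{notation}

All ultrafilters are non-principal. A family is \emph{centered} if its finite intersections are infinite. We write $A\subseteq^{\ast}B$ if $A\setminus B$ is finite, and $f\leq^{\ast}g$ if $f(n)\leq g(n)$ for all but finitely many $n$. A subset of $\omega^{\omega}$ is \emph{dominating} if it is $\leq^{\ast}$-cofinal. The least size of such a set is $\mathfrak{d}$, and $\mathfrak{c}=2^{\aleph_{0}}$. A \emph{pseudointersection} of a family is a set that is $\subseteq^{\ast}$-below all of its members. An ultrafilter on $\omega$ is a \textsf{P}\emph{-point} if it contains a pseudointersection of each of its countable subfamilies.

Let $\mathsf{fin}$ be the set of non-empty finite subsets of $\omega$. For $X\subseteq\mathsf{fin}$, let $\mathcal{C}(X)$ be the compact set of all $A\subseteq\omega$ that meet every element of $X$. Given an ultrafilter $\mathcal{U}$, we call $X$ $\mathcal{U}$\emph{-positive} if every member of $\mathcal{U}$ includes an element of $X$. This is the same as $\mathcal{C}(X)\subseteq\mathcal{U}$. Strong \textsf{P}-points were defined by Laflamme \cite{Laflamme}. We only use the following characterization from \cite{BHV} and \cite{HM}: $\mathcal{U}$ is a \emph{strong} \textsf{P}\emph{-point} if and only if every $\subseteq$-decreasing $\omega$-sequence of $\mathcal{U}$-positive sets has a $\mathcal{U}$-positive pseudointersection.

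A set of rationals is \emph{crowded} if it has no isolated points, \emph{perfect} if it is also non-empty and closed in $\mathbb{Q}$, and \emph{scattered} if it has no non-empty crowded subset. The largest crowded subset of $X$ is denoted by $K(X)$, so $X\setminus K(X)$ is scattered. Following van Douwen \cite{vD}, an ultrafilter on $\mathbb{Q}$ is \emph{Gruff} if it is generated by perfect sets.

The image of a function $f$ is $\im(f)$. By $\mathsf{H}(\theta)$ we denote the collection of sets of hereditary size less than $\theta$.

\section{Forcing preliminaries}\label{prelim}

We take $\mathbb{B}(\kappa)$ to be the measure algebra of $(2^{\omega})^{\kappa}$, and write $r=\langle r_{\xi}\mid\xi<\kappa\rangle$ for the generic point. Names for reals are identified with random variables. The following facts are standard (see \cite{KunenRandom} and \cite{Jech}).

\begin{enumerate}
\item[(R1)] Every name for a real is given by a Borel function of countably many coordinates.
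\item[(R2)] For every name $\dot{g}$ for an element of $\omega^{\omega}$, there is $h\in\omega^{\omega}$ such that the trivial condition forces $\dot{g}\leq^{\ast}h$.
\item[(R3)] Given $\varepsilon>0$, a random variable with finitely many values agrees, outside a set of measure at most $\varepsilon$, with one that depends on finitely many coordinates.
\item[(R4)] Permutations of $\kappa$ induce automorphisms of $\mathbb{B}(\kappa)$. The trivial condition decides every sentence whose parameters are in the ground model.
\end{enumerate}

We will also need three theorems about a supercompact cardinal $\chi$.

\begin{enumerate}
\item[(S1)] (Magidor \cite{Magidor}) If $\theta>\chi$ and $x\in V_{\theta}$, there are $\bar{\chi}<\bar{\theta}<\chi$ and an elementary embedding $j:V_{\bar{\theta}}\longrightarrow V_{\theta}$ with $j(\bar{\chi})=\chi$ and $x\in\im(j)$.
\item[(S2)] (Laver \cite{Laver}) After a forcing of size $\chi$, the supercompactness of $\chi$ is preserved by all $\chi$-directed closed forcings.
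\item[(S3)] (Solovay, see \cite{Jech}) $\sigma^{\aleph_{0}}\leq\sigma^{+}$ for every cardinal $\sigma\geq\chi$.
\end{enumerate}

Recall also the theorem of Levy and Solovay that a measurable cardinal remains measurable after any forcing of smaller size.

\section{Ultrafilters from a pathway}\label{ultra}

We use the following variant of the pathways of \cite{Cohen}, \cite{FH} and \cite{F}.

\begin{definition}
A \emph{pathway} is a $\subseteq$-increasing sequence $\langle W_{\alpha}\mid\alpha<\gamma\rangle$ with union $\mathsf{H}(\omega_{1})$ such that for every $\alpha<\gamma$:
\begin{enumerate}
\item $W_{\alpha}$ contains every element of $\mathsf{H}(\omega_{1})$ that is definable in $(\mathsf{H}(\omega_{1}),\in)$ with parameters from $W_{\alpha}$.
\item $W_{\alpha}\cap\omega^{\omega}$ is not dominating.
\end{enumerate}
\end{definition}

Given a pathway, we fix increasing functions $f_{\alpha}$ such that $f_{\alpha}\nleq^{\ast}h$ for all $h\in W_{\alpha}\cap\omega^{\omega}$. The length of a pathway is a limit ordinal, so by passing to a cofinal subsequence we may assume that $f_{\alpha}\in W_{\alpha+1}$. The two constructions in this section are adapted from \cite{DG} and \cite{FH} respectively. We include them because our hypothesis is formally different.

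\begin{proposition}\label{strong}
If there is a pathway, then there is a strong \textsf{P}-point.
\end{proposition}

\begin{proof}
Call $\mathcal{X}\subseteq\mathcal{P}(\mathsf{fin})$ \emph{consistent} if $\bigcup_{X\in\mathcal{X}}\mathcal{C}(X)$ is centered. For $F:\omega\longrightarrow\mathcal{P}(\mathsf{fin})$, let $F^{f}=\bigcup_{n}\big(F(n)\cap\mathcal{P}(f(n))\big)$. We recursively define $\mathcal{X}_{\alpha}\subseteq W_{\alpha}$ and $\mathcal{Y}_{\alpha}\subseteq W_{\alpha+1}$ as follows:
\begin{enumerate}
\item $\mathcal{X}_{\alpha}$ is a maximal consistent subset of $W_{\alpha}$ that includes $\bigcup_{\beta<\alpha}\mathcal{Y}_{\beta}$.
\item $\mathcal{Y}_{\alpha}$ consists of all $F^{f_{\alpha}}$ where $F\in W_{\alpha}$ is a decreasing sequence in $\mathcal{X}_{\alpha}$.
\end{enumerate}
Constant sequences show that $\mathcal{X}_{\alpha}\subseteq\mathcal{Y}_{\alpha}$. For the recursion to continue, it is enough that $\mathcal{Y}_{\alpha}$ is consistent.

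Let $F_{0},\dots,F_{m}$ be as in point 2 (repetitions are allowed) and let $B_{i}\in\mathcal{C}(F_{i}^{f_{\alpha}})$. By compactness and the consistency of $\mathcal{X}_{\alpha}$, for each $n$ there is a least $h(n)$ such that $\bigcap_{i\leq m}A_{i}$ meets $[n,h(n))$ whenever $A_{i}\in\mathcal{C}\big(F_{i}(n)\cap\mathcal{P}(h(n))\big)$ for all $i\leq m$. Since $h\in W_{\alpha}$, there are infinitely many $n$ with $h(n)\leq f_{\alpha}(n)$. For each of them we can take $A_{i}=B_{i}$, so $\bigcap_{i\leq m}B_{i}$ is infinite.

Let $\mathcal{U}$ be an ultrafilter that includes $\mathcal{C}(X)$ for all $X\in\bigcup_{\alpha}\mathcal{X}_{\alpha}$. Take a decreasing sequence $F$ of $\mathcal{U}$-positive sets and $\alpha$ with $F\in W_{\alpha}$. Every $F(n)$ is in $\mathcal{X}_{\alpha}$ by maximality. Hence $F^{f_{\alpha}}\in\mathcal{X}_{\alpha+1}$, and this is a $\mathcal{U}$-positive pseudointersection of $\im(F)$.
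\end{proof}

Fix a recursive one-to-one enumeration $\mathbb{Q}=\{q_{n}\mid n\in\omega\}$. For $k\geq1$, let $B(n,k)$ be the open interval with center $q_{n}$ and radius $\sqrt{2}/k$. Let $J_{f}(n)$ be the largest $B(n,k)$ that contains no $q_{m}$ with $m\leq f(n)$ and $m\neq n$. Define
\[
X(f)=\mathbb{Q}\setminus\bigcup\{J_{f}(n)\mid q_{n}\notin X\}.
\]
This is a closed set included in $X$, and it grows with $X$.

\begin{lemma}[\cite{FH}]\label{shrink}
If $X\in W_{\alpha}$ is crowded and unbounded from above, then $X(f_{\alpha})$ is perfect and unbounded from above.
\end{lemma}

\begin{proof}
Let $\varepsilon(m,N)>0$ be the least among $2^{-N}$ and the distances from $q_{m}$ to those $B(n,k)$ with $n<N$ that do not contain $q_{m}$. Let $h(N)$ be least such that $Y_{N}=X\cap\{q_{l}\mid l\leq h(N)\}$ contains:
\begin{enumerate}
\item a point above $N+2+\max_{n\leq N}|q_{n}|$;
\item for each $m\leq N$ with $q_{m}\in X$, a point $q$ with $0<|q-q_{m}|<\varepsilon(m,N)$.
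\end{enumerate}
Then $h\in W_{\alpha}$. Take any of the infinitely many $N$ with $h(N)\leq f_{\alpha}(N)$. The set $Y_{N}$ misses $J_{f_{\alpha}}(n)$ whenever $n\geq N$ and $q_{n}\notin X$. It follows that the point in 1 belongs to $X(f_{\alpha})$, and so does the point in 2 if $q_{m}\in X(f_{\alpha})$.
\end{proof}

\begin{proposition}\label{gruff}
If there is a pathway, then there is a Gruff ultrafilter.
\end{proposition}

\begin{proof}
Let $\mathcal{I}$ be the ideal generated by the scattered sets and the sets bounded from above. This time, call a family \emph{consistent} if none of its finite intersections is in $\mathcal{I}$. Let $\mathcal{X}_{\alpha}$ be a maximal consistent subset of $W_{\alpha}\cap\mathcal{P}(\mathbb{Q})$ that includes $\bigcup_{\beta<\alpha}\mathcal{Y}_{\beta}$, and let $\mathcal{Y}_{\alpha}=\mathcal{X}_{\alpha}\cup\{X(f_{\alpha})\mid X\in\mathcal{X}_{\alpha}\}$. A finite intersection from $\mathcal{Y}_{\alpha}$ includes $K(Y)(f_{\alpha})$ for some finite intersection $Y$ from $\mathcal{X}_{\alpha}$. So $\mathcal{Y}_{\alpha}$ is consistent by Lemma \ref{shrink}.

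Extend $\bigcup_{\alpha}\mathcal{X}_{\alpha}$ to an ultrafilter $\mathcal{U}$ disjoint from $\mathcal{I}$. If $A\in\mathcal{U}\cap W_{\alpha}$, then $K(A)\in\mathcal{U}\cap W_{\alpha}$, so $K(A)\in\mathcal{X}_{\alpha}$ by maximality. Therefore $K(A)(f_{\alpha})$ is a perfect subset of $A$ that belongs to $\mathcal{U}$.
\end{proof}

\section{Forcing pathways}\label{forcingpath}

The next definition keeps the only feature of high Davies trees that we need.

\begin{definition}
A \emph{resolution} of a set $A$ is a sequence $\langle A_{\eta}\mid\eta<\gamma\rangle$ of subsets of $A$ such that:
\begin{enumerate}
\item Every countable subset of $A$ is included in some $A_{\eta}$.
\item For every $\eta<\gamma$ there is a countable family $\mathcal{B}_{\eta}$ with $\bigcup_{\zeta<\eta}[A_{\zeta}]^{\leq\omega}=\bigcup_{B\in\mathcal{B}_{\eta}}[B]^{\leq\omega}$.
\end{enumerate}
\end{definition}

The following is essentially Theorem 8.1 of \cite{SS}. We give a short proof using a Jensen matrix (see \cite{FM}).

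\begin{lemma}\label{resolution}
If $(\ast)_{\kappa}$ holds, then $\kappa$ has a resolution by sets of size at most $\mathfrak{c}$.
\end{lemma}

\begin{proof}
We prove this for all cardinals $\mu\leq\kappa$ by induction. The case $\mu\leq\mathfrak{c}$ is trivial. If each term of a resolution is replaced by a resolution of that term, the result is again a resolution. So for $\mu>\mathfrak{c}$ it is enough to find a resolution by sets of size less than $\mu$.

If $\mu$ has uncountable cofinality, let $A_{\eta}=\eta$ for $\eta<\mu$. As $\mathcal{B}_{\eta}$ take a countable cofinal subset of $\eta$ if there is one, and $\{\eta\}$ otherwise.

Now let $\mu$ be the supremum of an increasing sequence $\langle\mu_{n}\mid n\in\omega\rangle$ of infinite cardinals. Write $[\mu]^{\leq\omega}=\{X_{\delta}\mid\delta<\mu^{+}\}$. By $\square_{\mu}$, there are clubs $C_{\delta}\subseteq\delta$ of size less than $\mu$, for limit $\delta<\mu^{+}$, such that $C_{\beta}=C_{\delta}\cap\beta$ whenever $\beta$ is a limit point of $C_{\delta}$. Put $A_{0,n}=\emptyset$ and $A_{\delta+1,n}=A_{\delta,n}\cup X_{\delta}$. For limit $\delta$, put $A_{\delta,n}=\bigcup_{\beta\in C_{\delta}}A_{\beta,n}$ if $|C_{\delta}|\leq\mu_{n}$, and $A_{\delta,n}=\emptyset$ otherwise.

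By induction, $|A_{\delta,n}|\leq\mu_{n}$ and $A_{\delta,n}\subseteq A_{\delta,n+1}$, and if $\beta<\delta$ then $A_{\beta,n}\subseteq A_{\delta,n}$ for all large $n$. Thus the families $\mathcal{A}_{\delta}=\bigcup_{n}[A_{\delta,n}]^{\leq\omega}$ increase and cover $[\mu]^{\leq\omega}$. If $\delta$ has uncountable cofinality, each countable subset of $A_{\delta,n}$ is included in $A_{\beta,n}$ for some limit point $\beta$ of $C_{\delta}$, so $\mathcal{A}_{\delta}=\bigcup_{\beta<\delta}\mathcal{A}_{\beta}$. Hence for every $\delta$, the family $\bigcup_{\beta<\delta}\mathcal{A}_{\beta}$ is a union of countably many of the $\mathcal{A}_{\beta}$ with $\beta\leq\delta$. It follows that the sets $A_{\delta,n}$, in lexicographic order, form a resolution.
\end{proof}

Let $E$ be the set of injective functions from $\omega$ to $\kappa$. The \emph{pattern} of $u,v\in E$ is the relation $\pi(u,v)=\{(m,n)\mid u(m)=v(n)\}$. Fix an increasing sequence $\langle M_{\alpha}\mid\alpha<\mathfrak{c}\rangle$ of elementary submodels of $\mathsf{H}(\mathfrak{c}^{+})$, with $|M_{\alpha}|\leq|\alpha|+\aleph_{0}$, whose union includes $\mathsf{H}(\omega_{1})$ and contains all functions from $\omega$ to $\mathfrak{c}$.

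\begin{lemma}\label{levels}
If $(\ast)_{\kappa}$ holds, there is $\ell:E\longrightarrow\mathfrak{c}$ such that $\pi(u,v)\in M_{\alpha}$ whenever $\ell(u),\ell(v)\leq\alpha$.
\end{lemma}

\begin{proof}
Take a resolution as in Lemma \ref{resolution} and injections $e_{\eta}:A_{\eta}\longrightarrow\mathfrak{c}$. Let $\eta(u)$ be the least $\eta$ with $\im(u)\subseteq A_{\eta}$. For each infinite $B\in\mathcal{B}_{\eta(u)}$, choose $u_{B}\in E$ with $\im(u)\cap B\subseteq\im(u_{B})\subseteq B$. Note that $\eta(u_{B})<\eta(u)$. By recursion on $\eta(u)$, pick $\ell(u)$ above every $\ell(u_{B})$ and so large that $M_{\ell(u)}$ contains $e_{\eta(u)}\circ u$ and every $\pi(u,u_{B})$. This is possible because $\mathfrak{c}$ has uncountable cofinality.

We check the conclusion by induction on $\max\{\eta(u),\eta(v)\}$. If $\eta(u)=\eta(v)=\eta$, then $\pi(u,v)$ is computed from $e_{\eta}\circ u$ and $e_{\eta}\circ v$. Otherwise we may assume $\eta(v)<\eta(u)$, so $\im(v)\subseteq B$ for some $B\in\mathcal{B}_{\eta(u)}$. Then $\pi(u,v)$ is the composition of $\pi(u,u_{B})$ and $\pi(u_{B},v)$. The first is in $M_{\alpha}$ by construction, and the second by the inductive hypothesis.
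\end{proof}

In view of Propositions \ref{strong} and \ref{gruff}, the next result completes the proof of Theorem \ref{positive}.

\begin{theorem}
If $\mathfrak{d}=\mathfrak{c}$, $\kappa$ is uncountable and $(\ast)_{\kappa}$ holds, then $\mathbb{B}(\kappa)$ forces that there is a pathway.
\end{theorem}

\begin{proof}
In the extension, for $\alpha<\mathfrak{c}^{V}$, let $W_{\alpha}$ consist of the elements of $\mathsf{H}(\omega_{1})$ that are definable in $(\mathsf{H}(\omega_{1}),\in)$ with parameters from
\[
\big(M_{\alpha}\cap\mathsf{H}(\omega_{1})^{V}\big)\cup\{r\circ u\mid u\in E,\ \ell(u)\leq\alpha\}.
\]
These sets increase and are closed under definability. They cover $\mathsf{H}(\omega_{1})$ by (R1). We must show that $W_{\alpha}\cap\omega^{\omega}$ is not dominating.

Work in $V$. Consider a formula $\varphi$, a tuple $\vec{z}$ from $M_{\alpha}\cap\mathsf{H}(\omega_{1})$ and $u_{0},\dots,u_{m}\in E$ with $\ell(u_{i})\leq\alpha$. Let $\dot{g}(\varphi,\vec{z},\vec{u})$ name the element of $\omega^{\omega}$ that $\varphi$ defines from $\vec{z}$ and the $r\circ u_{i}$, or the zero function if it defines none. Suppose $\pi(u_{i},u_{j})=\pi(v_{i},v_{j})$ for all $i,j\leq m$. Then $u_{i}(n)\mapsto v_{i}(n)$ is a well defined bijection between countable sets, so it extends to a permutation of $\kappa$. By (R4), if the trivial condition forces $\dot{g}(\varphi,\vec{z},\vec{u})\leq^{\ast}h$, it also forces $\dot{g}(\varphi,\vec{z},\vec{v})\leq^{\ast}h$.

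The bound given by (R2) can therefore be chosen to depend only on $\varphi$, $\vec{z}$ and the patterns. By Lemma \ref{levels}, at most $|M_{\alpha}|<\mathfrak{d}$ bounds are used. A function that is dominated by none of them is dominated by no element of $W_{\alpha}$.
\end{proof}

\section{No P-points from the staircase principle}\label{stairs}

We now begin the proof of Theorem \ref{negative}.

\begin{definition}
A \emph{staircase} is a sequence $s=\langle(k_{i},a_{i})\mid i\in\omega\rangle$ in $\omega\times\omega$ that is strictly increasing in both coordinates. The pairs $(k_{i},a_{i})$ are its \emph{corners}, and its \emph{body} is
\[
\mathsf{bd}(s)=\{(k_{i},n)\mid i\in\omega\wedge a_{i}<n<a_{i+1}\}.
\]
We say that $s$ \emph{is above} $f\in\omega^{\omega}$ if $f(k_{i})\leq a_{i}$ for every $i$.
\end{definition}

Let $\mathsf{Par}(\kappa)$ be the set of partial functions from $\omega\times\omega$ to $\kappa$.

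\begin{definition}
The \emph{staircase principle} $\St(\kappa)$ is the following statement. For every $F:\mathsf{Par}(\kappa)\longrightarrow[\kappa]^{\leq\mathfrak{c}}$ there is an injective $u:\omega\times\omega\longrightarrow\kappa$ such that above every $f\in\omega^{\omega}$ there is a staircase $s$ with
\[
u(k,a)\notin F(u\rest\mathsf{bd}(s))\quad\text{for every corner }(k,a)\text{ of }s.
\]
\end{definition}

Informally, the values of $u$ at the corners cannot be guessed from its values on the body. Clearly $\St(\kappa)$ implies $\St(\kappa^{\prime})$ for all $\kappa^{\prime}\geq\kappa$.

The partial sums in the next proof are modeled on the parity sets that Chodounsk\'{y} and Guzm\'{a}n attach to Silver reals, and the idea of using a different real on each interval is also taken from their argument (see \cite{CG} and \cite{CGV}). Their proof rests on changing a Silver condition at infinitely many places, which has no counterpart for random forcing. We use $\St(\kappa)$ instead, to find two names that differ in the right way.

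\begin{theorem}\label{noppoints}
If $\St(\kappa)$ holds, then $\mathbb{B}(\kappa)$ forces that there are no \textsf{P}-points.
\end{theorem}

\begin{proof}
Assume otherwise. By (R4), there is a name $\dot{\mathcal{U}}$ that the trivial condition forces to be a \textsf{P}-point. We regard $2^{k}$ as a group under coordinatewise addition modulo $2$. For every injective $u:\omega\times\omega\longrightarrow\kappa$, define the random variables
\[
y_{k,n}^{u}=\sum_{l\leq n}\big(r_{u(k,l)}\rest k\big)\in2^{k}.
\]
Let $e_{k}^{u}$ name the unique element of $2^{k}$ for which $A_{k}^{u}=\{n\mid y_{k,n}^{u}=e_{k}^{u}\}$ is in $\dot{\mathcal{U}}$. By (R1), there is a countable $S_{u}\subseteq\kappa$ that includes $\im(u)$ and such that every $e_{k}^{u}$ depends only on the coordinates in $S_{u}$. By (R3), there are random variables $d_{k}^{u}$, each depending on a finite set of coordinates $S_{u,k}$, such that $d_{k}^{u}\neq e_{k}^{u}$ has probability at most $2^{-k}$.

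\begin{claim}
There is $f_{u}\in\omega^{\omega}$ such that:
\begin{enumerate}
\item $u(k,n)\notin S_{u,k}$ whenever $n\geq f_{u}(k)$.
\item The trivial condition forces that $Z_{u}=\{n\mid\forall k\,(f_{u}(k)\leq n\rightarrow n\in A_{k}^{u})\}$ is in $\dot{\mathcal{U}}$.
\end{enumerate}
\end{claim}

Choose names $\dot{P}$ and $\dot{g}$ for which it is forced that $\dot{P}\in\dot{\mathcal{U}}$ and $\dot{P}\setminus\dot{g}(k)\subseteq A_{k}^{u}$ for all $k$. By (R2), there is $f_{u}$ such that $\dot{g}\leq^{\ast}f_{u}$ is forced. As $u$ is injective, we can increase $f_{u}$ to get point 1. In any generic extension there is $m$ with $g(k)\leq f_{u}(k)$ for all $k\geq m$, and then $P\cap\bigcap_{k<m}A_{k}^{u}\subseteq Z_{u}$. This proves the claim.

\medskip

For $w\in\mathsf{Par}(\kappa)$ and $f\in\omega^{\omega}$, let $v(w,f)$ be some injective $v:\omega\times\omega\longrightarrow\kappa$ with $w\subseteq v$ and $f_{v}=f$, if there is one. Let $F(w)$ be the union of the sets $S_{v(w,f)}$, over all $f$ for which $v(w,f)$ is defined. Then $|F(w)|\leq\mathfrak{c}$.

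Let $u$ be given by $\St(\kappa)$ for this $F$. Put $f=f_{u}$ and take the corresponding staircase $s=\langle(k_{i},a_{i})\mid i\in\omega\rangle$ above $f$. Let $w=u\rest\mathsf{bd}(s)$. The function $v=v(w,f)$ is defined, since $u$ itself is a candidate. So $u$ and $v$ agree on $\mathsf{bd}(s)$, we have $f_{u}=f_{v}=f$, and $u(k_{i},a_{i})\notin S_{v}$ for every $i$. Let $E_{i}$ be the event
\[
y_{k_{i},a_{i}}^{u}+y_{k_{i},a_{i}}^{v}=e_{k_{i}}^{u}+e_{k_{i}}^{v}.
\]

\begin{claim}
The event $E_{i}$ has probability at most $2^{1-k_{i}}$, and it occurs whenever $Z_{u}\cap Z_{v}$ meets $[a_{i},a_{i+1})$.
\end{claim}

Write $k=k_{i}$, $a=a_{i}$ and $\xi=u(k,a)$. If $E_{i}$ occurs and $d_{k}^{u}=e_{k}^{u}$, then
\[
r_{\xi}\rest k=\sum_{l<a}\big(r_{u(k,l)}\rest k\big)+y_{k,a}^{v}+e_{k}^{v}+d_{k}^{u}.
\]
The right side does not depend on the coordinate $\xi$. For the first term this is because $u$ is injective, for the next two because $\xi\notin S_{v}$, and for the last because $a\geq f_{u}(k)$. So this equation has probability $2^{-k}$, and $E_{i}$ has probability at most $2^{-k}+2^{-k}$.

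Now let $n\in Z_{u}\cap Z_{v}\cap[a_{i},a_{i+1})$. Since $f(k)\leq n$, we have $y_{k,n}^{u}=e_{k}^{u}$ and $y_{k,n}^{v}=e_{k}^{v}$. If $a<l\leq n$, then $(k,l)\in\mathsf{bd}(s)$, so $u(k,l)=v(k,l)$. These summands cancel, which gives $y_{k,n}^{u}+y_{k,n}^{v}=y_{k,a}^{u}+y_{k,a}^{v}$. Hence $E_{i}$ occurs, and the claim is proved.

\medskip

The $k_{i}$ are distinct, so by the Borel--Cantelli Lemma it is forced that only finitely many $E_{i}$ occur. Then $Z_{u}\cap Z_{v}$ is a finite member of $\dot{\mathcal{U}}$, which is impossible.
\end{proof}

\section{Combinatorics of boxes}\label{boxes}

Our forcing could be defined from measures. In order to reach $\aleph_{\omega^{2}}$, we use a substitute that is available on successor cardinals.

\begin{definition}
Let $\rho$ be an infinite cardinal. A non-empty $\mathcal{H}\subseteq\mathcal{P}(I)$ is a $\rho$\emph{-deciding family on} $I$ if:
\begin{enumerate}
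\item Every member of $\mathcal{H}$ has size greater than $\rho$.
\item Every $\subseteq$-decreasing sequence in $\mathcal{H}$ of length at most $\rho$ has a lower bound in $\mathcal{H}$.
\item For all $H\in\mathcal{H}$ and $A\subseteq I$, either $H\cap A$ or $H\setminus A$ includes a member of $\mathcal{H}$.
\end{enumerate}
\end{definition}

The next lemma is a form of a well-known result of Laver and of Galvin, Jech and Magidor (see \cite{GJM}).

\begin{lemma}\label{collapse}
Let $\sigma\leq\rho<\lambda$ be infinite cardinals with $\lambda$ measurable. The Levy collapse $\Col(\rho^{+},{<}\lambda)$ forces that there is a $\rho$-deciding family on $[\sigma,\lambda)$.
\end{lemma}

\begin{proof}
Let $U$ be a normal measure on $\lambda$ and let $G$ be generic. Consider the pairs $(B,q)\in V$ where $B\in U$, $B\subseteq[\sigma,\lambda)$ and $q=\langle q_{\alpha}\mid\alpha\in B\rangle$ is a sequence of conditions such that $q_{\alpha}$ uses only coordinates in $[\alpha,\lambda)$. Let $\mathcal{H}$ consist of the sets $H(B,q)=\{\alpha\in B\mid q_{\alpha}\in G\}$. Each condition is compatible with $q_{\alpha}$ for all large $\alpha\in B$, so these sets have size $\lambda$.

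Suppose $p$ forces $H(B^{\prime},q^{\prime})\subseteq H(B,q)$. For every large $\alpha\in B\cap B^{\prime}$, the condition $p\cup q_{\alpha}^{\prime}$ forces $q_{\alpha}\in\dot{G}$, so $q_{\alpha}\subseteq q_{\alpha}^{\prime}$. Now take a decreasing sequence $\langle H(B^{i},q^{i})\mid i<\delta\rangle$ with $\delta\leq\rho$. By the closure of the forcing, the sequence of pairs is in $V$. Hence there is $B\in U$, included in every $B^{i}$, such that $\langle q_{\alpha}^{i}\mid i<\delta\rangle$ is $\subseteq$-increasing for all $\alpha\in B$. With $q_{\alpha}=\bigcup_{i}q_{\alpha}^{i}$, the set $H(B,q)$ is a lower bound.

Finally, take a pair $(B,q)$, a name $\dot{A}$ and a condition $p$. For each large inaccessible $\alpha\in B$, extend $p\cup q_{\alpha}$ to some $p_{\alpha}$ that decides whether $\alpha\in\dot{A}$. By normality, there is $B^{\prime}\subseteq B$ in $U$ on which both the decision and the part $p^{\prime}$ of $p_{\alpha}$ below $\alpha$ are constant. Let $q_{\alpha}^{\prime}=p_{\alpha}\setminus p^{\prime}$. Then $p^{\prime}$ extends $p$ and forces that $H(B^{\prime},q^{\prime})$ is included in $H(B,q)\cap\dot{A}$ or in $H(B,q)\setminus\dot{A}$.
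\end{proof}

\begin{definition}
Let $\chi$ be an infinite cardinal. A \emph{system above} $\chi$ is a family $\mathcal{S}=\langle(\lambda_{k,n},\mathcal{H}_{k,n})\mid k,n\in\omega\rangle$ such that:
\begin{enumerate}
\item The $\lambda_{k,n}$ are cardinals above $\chi$, strictly increasing in the lexicographic order of the indices.
\item $\mathcal{H}_{k,n}$ is a $(\sigma_{k,n})^{\aleph_{0}}$-deciding family on $I_{k,n}=[\sigma_{k,n},\lambda_{k,n})$, where $\sigma_{k,n}$ is the supremum of $\chi$ and all earlier $\lambda_{j,m}$.
\end{enumerate}
The \emph{height} of $\mathcal{S}$ is the supremum of the $\lambda_{k,n}$.
\end{definition}

\begin{proposition}\label{system}
Let $\chi$ be supercompact, with a set of measurable cardinals of order type $\omega^{2}$ above it. In some forcing extension, $\chi$ is supercompact and there is a system above $\chi$ of height $\chi^{+\omega^{2}}$.
\end{proposition}

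\begin{proof}
First force as in (S2). List the measurable cardinals increasingly as $\langle\lambda_{\xi}\mid\xi<\omega^{2}\rangle$, identifying $\omega\cdot k+n$ with $(k,n)$, and define $\sigma_{\xi}$ as above. Iterate with full support, using $\Col(\sigma_{\xi}^{++},{<}\lambda_{\xi})$ at stage $\xi$. The iteration and its initial segments are $\chi$-directed closed, so $\chi$ is supercompact at every stage and at the end.

At stage $\xi$ the cardinal $\lambda_{\xi}$ is still measurable, and $\sigma_{\xi}^{\aleph_{0}}\leq\sigma_{\xi}^{+}$ by (S3). Lemma \ref{collapse} with $\rho=\sigma_{\xi}^{+}$ provides $\mathcal{H}_{\xi}$. The later stages add no sequences of length at most $\lambda_{\xi}$, so $\lambda_{\xi}$ remains a cardinal and $\mathcal{H}_{\xi}$ keeps its properties. In the final model $\lambda_{\xi}=\sigma_{\xi}^{+3}$ for every $\xi$, so the height is $\chi^{+\omega^{2}}$.
\end{proof}

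Until the end of Section \ref{namba}, fix an infinite cardinal $\chi$ and a system $\mathcal{S}$ above $\chi$ of height $\Lambda$. We do not assume that $\chi$ is large. Let $X_{k}=\prod_{n}I_{k,n}$ and $\rho_{k}=(\sigma_{k,0})^{\aleph_{0}}$. A $k$\emph{-box} is a set $\prod_{n}H_{n}\subseteq X_{k}$ where $H_{n}\in\mathcal{H}_{k,n}$ for all $n$. We will repeatedly use the following remarks:

\begin{enumerate}
\item[(B1)] Both $\mathfrak{c}$ and the size of $\prod_{j<k}X_{j}$ are at most $\rho_{k}$.
\item[(B2)] If $j\geq k$, the intersection of a decreasing sequence of $j$-boxes of length at most $\rho_{k}$ includes a $j$-box.
\end{enumerate}

A set $A\subseteq X_{k}$ is \emph{dense in} a $k$-box $R$ if it meets every $k$-box included in $R$. In that case it is also dense in every smaller box.

\begin{lemma}\label{projection}
Let $A$ be dense in the $k$-box $R$ and let $b\in\omega$. There is a $k$-box $\prod_{n}H_{n}\subseteq R$ such that every element of $\prod_{n<b}H_{n}$ extends to an element of $A$.
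\end{lemma}

\begin{proof}
We show by induction on $b$ that for every $Y\subseteq\prod_{n<b}I_{k,n}$, every $k$-box can be shrunk so that $\prod_{n<b}H_{n}$ is included in $Y$ or disjoint from it. This is trivial for $b=0$. For $b+1$, note that $\prod_{n<b}I_{k,n}$ has size at most $\sigma_{k,b}$. Going through its elements $x$ one at a time, shrink $H_{b}$ until the truth of $x^{\frown}\xi\in Y$ does not depend on $\xi\in H_{b}$. Then apply the inductive hypothesis to the set of $x$ for which it is true.

Now let $Y=\{x\rest b\mid x\in A\}$. The resulting box meets $A$, so the first alternative holds.
\end{proof}

\section{A Namba type forcing}\label{namba}

By a \emph{tree} we mean a non-empty $T\subseteq\bigcup_{k}\prod_{j<k}X_{j}$ that is closed under initial segments. For $t\in T$, let $\suc_{T}(t)=\{x\mid t^{\frown}x\in T\}$ and let $T_{t}$ be the set of nodes of $T$ comparable with $t$. The letters $\vec{R}$ and $\vec{Q}$ stand for sequences whose $k$-th term is a $k$-box. We say that $\vec{Q}$ is a \emph{shrinking} of $\vec{R}$ if $Q_{k}\subseteq R_{k}$ for all $k$. A node $t$ \emph{splits} in $(T,\vec{R})$ if $\suc_{T}(t)$ is dense in $R_{|t|}$.

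\begin{definition}
$\mathbb{P}(\mathcal{S})$ is the set of all $(T,\vec{R})$ such that every node of the tree $T$ has an extension that splits in $(T,\vec{R})$. We let $(S,\vec{Q})\leq(T,\vec{R})$ if $S\subseteq T$ and $Q_{k}\subseteq R_{k}$ for all but finitely many $k$.
\end{definition}

Shrinking $\vec{R}$ preserves splitting, and changing finitely many of its terms gives an equivalent condition. For each $k$, the conditions $(T_{t},\vec{R})$ with $t\in T$ and $|t|=k$ are predense below $(T,\vec{R})$. It follows that the trees in a generic filter have a unique common branch $\langle x_{k}\mid k\in\omega\rangle$. Define $u_{gen}:\omega\times\omega\longrightarrow\Lambda$ by $u_{gen}(k,n)=x_{k}(n)$. This function is injective, since the intervals $I_{k,n}$ are pairwise disjoint.

We first prove a version for boxes of the partition theorem for Namba trees (compare with \cite{RS}).

\begin{lemma}\label{homogeneous}
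Let $(T,\vec{R})$ be a condition and $c:T\longrightarrow\omega$. Let $\Sigma$ be a set of splitting nodes such that every branch of $T$ has infinitely many initial segments in $\Sigma$. There is $(S,\vec{Q})\leq(T,\vec{R})$ such that $c$ is constant on each level of $S$ and every node of $S\cap\Sigma$ splits in $(S,\vec{Q})$.
\end{lemma}

\begin{proof}
Let $t\in T$ and $z\in\omega^{\omega}$. A $\vec{Q}$\emph{-witness} for $(t,z)$ is a branch $b$ of $T$ through $t$ such that:
\begin{enumerate}
\item $c(b\rest k)=z(k)$ for all $k$.
\item $b(k)\in Q_{k}$ whenever $k\geq|t|$ and $b\rest k\in\Sigma$.
\end{enumerate}
We say that $\vec{Q}$ \emph{rejects} $(t,z)$ if there is no such witness. Rejection is preserved by shrinking, and it depends only on the boxes of index at least $|t|$.

We shrink $\vec{R}$ in $\omega$ rounds. In round $k$, go through the pairs $(t,z)$ with $|t|=k$. If some shrinking of the current sequence rejects the pair, pass to one that does, changing only boxes of index at least $k$. By (B1) and (B2), we can take lower bounds at limit steps and at the end of the round. The $k$-th box is not changed after round $k$, so we obtain a final sequence $\vec{Q}$. It has the following property:
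\begin{itemize}
\item[$(\dagger)$] If a shrinking of $\vec{Q}$ rejects a pair, then so does $\vec{Q}$.
\end{itemize}

Since the nodes of $\Sigma$ split, $T$ has a branch $b$ with $b(k)\in Q_{k}$ whenever $b\rest k\in\Sigma$. Put $z(k)=c(b\rest k)$. Let $S$ be the set of all $t\in T$ such that $\vec{Q}$ rejects $(t^{\prime},z)$ for no $t^{\prime}\subseteq t$. Then $\emptyset\in S$, and $c(t)=z(|t|)$ for all $t\in S$. A $\vec{Q}$-witness for $(t,z)$ is also a witness for each of its longer initial segments. So if $t\in S$, every $\vec{Q}$-witness for $(t,z)$ is a branch of $S$. In particular, every node of $S$ has an extension in $S\cap\Sigma$.

Let $t\in S\cap\Sigma$ have length $k$ and let $Q^{\prime}\subseteq Q_{k}$ be a box. By $(\dagger)$, the pair $(t,z)$ still has a witness $b^{\prime}$ when $Q_{k}$ is replaced by $Q^{\prime}$. Then $b^{\prime}(k)\in Q^{\prime}\cap\suc_{S}(t)$. This shows that $t$ splits in $(S,\vec{Q})$.
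\end{proof}

Call a condition \emph{uniform} if there are infinitely many $k$ such that all of its nodes of length $k$ split.

\begin{proposition}\label{noreals}
Let $\dot{g}$ be a $\mathbb{P}(\mathcal{S})$-name for an element of $\omega^{\omega}$. Every condition has a uniform extension that decides all values of $\dot{g}$. In particular, $\mathbb{P}(\mathcal{S})$ adds no reals.
\end{proposition}

\begin{proof}
We prune the given condition in $\omega$ stages, and \emph{mark} some nodes along the way. At stage $k$, a node of length $k$ of the current tree is \emph{active} if $k=0$ or its immediate predecessor has been marked. We treat the active nodes $t$ one at a time, as follows.

Let $(T,\vec{R})$ be the current condition. Choose $(T^{\prime},\vec{Q})\leq(T_{t},\vec{R})$ that decides $\dot{g}\rest k$. By changing finitely many boxes, we may assume that $\vec{Q}$ is a shrinking of $\vec{R}$ and that $Q_{j}=R_{j}$ for $j<k$. Pick $t^{\prime}\supseteq t$ that splits in $(T^{\prime},\vec{Q})$ and mark it. Replace the part of $T$ above $t$ with that of $T_{t^{\prime}}^{\prime}$, and replace $\vec{R}$ with $\vec{Q}$. At limit steps and at the end of the stage, use (B1) and (B2) to bound the boxes.

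After stage $k$, neither the nodes of length at most $k$ nor the boxes of index at most $k$ change. Let $(T^{\ast},\vec{R}^{\ast})$ be the limit. Above an active node $t$, the tree does not branch before the node $t^{\prime}$ that was marked for it, and the next active nodes are the immediate successors of $t^{\prime}$. Thus $t^{\prime}$ never loses an immediate successor, so it splits in $(T^{\ast},\vec{R}^{\ast})$. Moreover, every node of $T^{\ast}$ lies on a branch, and every branch passes through infinitely many marked nodes. Hence $(T^{\ast},\vec{R}^{\ast})$ is a condition, and $(T_{t}^{\ast},\vec{R}^{\ast})$ decides $\dot{g}\rest|t|$ for every active $t$.

Let $c(t)$ code whether $t$ is marked, whether it is active and, if it is active, the value decided for $\dot{g}\rest|t|$. Apply Lemma \ref{homogeneous}, with $\Sigma$ the set of marked nodes, to get $(S,\vec{Q})$. For infinitely many $k$, all nodes of $S$ of length $k$ are marked, so this condition is uniform. For each such $k$, all nodes of length $k+1$ are active and give the same value to $\dot{g}\rest(k+1)$. By predensity, $(S,\vec{Q})$ forces that value.
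\end{proof}

We can now show that the generic function has the staircases we want, as long as the set mapping comes from the ground model.

\begin{proposition}\label{generic}
Let $\Phi:\mathsf{Par}(\Lambda)\longrightarrow[\Lambda]^{\leq\chi}$ and $f\in\omega^{\omega}$. Then $\mathbb{P}(\mathcal{S})$ forces that there is a staircase $s$ above $f$ such that $w=u_{gen}\rest\mathsf{bd}(s)$ is in $V$ and $u_{gen}(k,a)\notin\Phi(w)$ for every corner $(k,a)$ of $s$.
\end{proposition}

\begin{proof}
By Proposition \ref{noreals}, it is enough to extend a uniform condition $(T,\vec{R})$ to one that forces this. Let $D$ be an infinite set such that all nodes with length in $D$ split. Choose a staircase $s=\langle(k_{i},a_{i})\mid i\in\omega\rangle$ above $f$ such that every $k_{i}$ is in $D$ and $D^{\prime}=D\setminus\{k_{i}\mid i\in\omega\}$ is infinite.

Fix $i$. Apply Lemma \ref{projection} successively to the sets $\suc_{T}(t)$ with $|t|=k_{i}$, using (B1) and (B2). We get a single box $\prod_{n}H_{n}^{i}\subseteq R_{k_{i}}$ such that, for every $t\in T$ of length $k_{i}$, every element of $\prod_{n<a_{i+1}}H_{n}^{i}$ extends to an element of $\suc_{T}(t)$.

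We first choose the values on the whole body: pick $w:\mathsf{bd}(s)\longrightarrow\Lambda$ with $w(k_{i},n)\in H_{n}^{i}$. Only then do we choose the values at the corners: pick $\xi_{i}\in H_{a_{i}}^{i}\setminus\Phi(w)$, which is possible because $|H_{a_{i}}^{i}|>\chi$. Let
\[
Y_{i}=\{x\in X_{k_{i}}\mid x(a_{i})=\xi_{i}\text{ and }x(n)=w(k_{i},n)\text{ for }a_{i}<n<a_{i+1}\}.
\]
The set $Y_{i}$ meets $\suc_{T}(t)$ for every $t\in T$ of length $k_{i}$. Let $S$ consist of all $t\in T$ such that $t(k_{i})\in Y_{i}$ whenever $k_{i}<|t|$. Every node of $S$ has a successor in $S$, and those with length in $D^{\prime}$ keep all of their immediate successors. So $(S,\vec{R})$ is a condition. It forces that $u_{gen}$ extends $w$ and that $u_{gen}(k_{i},a_{i})=\xi_{i}$ for every $i$.
\end{proof}

\section{Forcing the staircase principle}\label{forcingstairs}

It remains to deal with the set mappings of the extension. For this we force with a small copy of the system, and move its generic function upward by an elementary embedding. The right copy is found by contradiction, in the way Eskew and Hayut \cite{EH} find a small collapse that gives an instance of Chang's Conjecture.

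\begin{theorem}\label{consistency}
Let $\chi$ be supercompact and let $\mathcal{S}$ be a system above $\chi$ of height $\Lambda$. There is a forcing $\mathbb{P}\in V_{\chi}$ that adds no reals and such that some condition of $\mathbb{P}\ast\dot{\Col}(\omega_{1},\chi)$ forces \textsf{CH} and $\St(\Lambda)$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the set of forcings in $V_{\chi}$ that add no reals. For $\mathbb{P}\in\Gamma$, write $\mathbb{P}^{+}=\mathbb{P}\ast\dot{\Col}(\omega_{1},\chi)$. This forcing has a dense subset of size $\chi$, adds no reals and forces \textsf{CH}. Assume that the theorem fails. Then for every $\mathbb{P}\in\Gamma$ there is a $\mathbb{P}^{+}$-name $\dot{F}_{\mathbb{P}}$ that the trivial condition forces to be a counterexample to $\St(\Lambda)$. For $w\in\mathsf{Par}(\Lambda)$, define
\[
\Phi(w)=\{\xi<\Lambda\mid\exists\,\mathbb{P}\in\Gamma\ \exists p\in\mathbb{P}^{+}\ (p\Vdash\xi\in\dot{F}_{\mathbb{P}}(w))\}.
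\]
Each $\dot{F}_{\mathbb{P}}(w)$ is forced to have size at most $\omega_{1}$, each $\mathbb{P}^{+}$ is $\chi^{+}$-cc, and $|\Gamma|\leq\chi$. Therefore $|\Phi(w)|\leq\chi$.

By (S1), there are $\bar{\chi}<\bar{\theta}<\chi$ and an elementary $j:V_{\bar{\theta}}\longrightarrow V_{\Lambda+\omega}$ such that $j(\bar{\chi},\bar{\mathcal{S}},\bar{\Lambda},\bar{\Phi})=(\chi,\mathcal{S},\Lambda,\Phi)$ for some $\bar{\mathcal{S}}$, $\bar{\Lambda}$ and $\bar{\Phi}$. Here $\bar{\theta}=\bar{\Lambda}+\omega$, so $V_{\bar{\theta}}$ is correct about the notions involved. That is, $\bar{\mathcal{S}}$ is a system above $\bar{\chi}$ of height $\bar{\Lambda}$, and $\bar{\Phi}:\mathsf{Par}(\bar{\Lambda})\longrightarrow[\bar{\Lambda}]^{\leq\bar{\chi}}$. By Proposition \ref{noreals}, the forcing $\mathbb{P}=\mathbb{P}(\bar{\mathcal{S}})$ belongs to $\Gamma$.

Work in an extension by $\mathbb{P}^{+}$. Let $F$ be the value of $\dot{F}_{\mathbb{P}}$ and let $u=j\circ u_{gen}$, which is an injective function from $\omega\times\omega$ to $\Lambda$. Take any $f\in\omega^{\omega}$. No reals were added, so $f\in V$. By Proposition \ref{generic}, applied to $\bar{\mathcal{S}}$ and $\bar{\Phi}$, there is a staircase $s$ above $f$ such that $\bar{w}=u_{gen}\rest\mathsf{bd}(s)$ is in $V$ and $u_{gen}(k,a)\notin\bar{\Phi}(\bar{w})$ for every corner $(k,a)$.

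Since $\bar{w}\in V_{\bar{\theta}}$ and its domain is a subset of $\omega\times\omega$, we have $j(\bar{w})=j\circ\bar{w}=u\rest\mathsf{bd}(s)$. By elementarity, $u(k,a)\notin\Phi(j(\bar{w}))$ for every corner $(k,a)$. By the definition of $\Phi$, we have $F(j(\bar{w}))\subseteq\Phi(j(\bar{w}))$. Thus $u(k,a)\notin F(u\rest\mathsf{bd}(s))$ for every corner. As $f$ was arbitrary, $F$ is not a counterexample to $\St(\Lambda)$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{negative}]
By Proposition \ref{system}, we may assume that $\chi$ is supercompact and that there is a system above $\chi$ of height $\Lambda=\chi^{+\omega^{2}}$. Force below the condition given by Theorem \ref{consistency}. The extension satisfies \textsf{CH} and $\St(\Lambda)$. The forcing preserves $\omega_{1}$ and all cardinals above $\chi$, and it collapses $\chi$ to $\omega_{1}$. Hence $\Lambda$ becomes $\aleph_{\omega^{2}}$. So $\St(\kappa)$ holds for every $\kappa\geq\aleph_{\omega^{2}}$, and Theorem \ref{noppoints} applies.
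\end{proof}

Dow and Guzm\'{a}n also asked whether \textsf{CH} implies that all Cohen and random algebras have their \emph{transformation property}. They proved that, under \textsf{CH}, a ccc forcing with this property that adds no dominating reals forces that there is a \textsf{P}-point \cite{DG}. So this question has a negative answer as well.

\begin{corollary}
In the model of Theorem \ref{negative}, \textsf{CH} holds and $\mathbb{B}(\aleph_{\omega^{2}})$ does not have the transformation property.
\end{corollary}

\section{Open Questions}

Under \textsf{CH}, the least $\kappa$ for which $\mathbb{B}(\kappa)$ leaves no \textsf{P}-points, if there is one, is at least $\aleph_{\omega}$. We have shown that it can be at most $\aleph_{\omega^{2}}$. Our construction spends infinitely many cardinals on each set $\{k\}\times\omega$, and we do not know if this can be avoided.

\begin{problem}
Does \textsf{CH} imply that $\mathbb{B}(\aleph_{\omega})$ forces that there is a \textsf{P}-point?
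\end{problem}

The proof of Theorem \ref{noppoints} diagonalizes countably many members of the ultrafilter at once, and it does not seem to apply to Gruff ultrafilters.

\begin{problem}
Is there a Gruff ultrafilter after adding $\aleph_{\omega^{2}}$ random reals to the model of Theorem \ref{negative}?
\end{problem}

\begin{problem}
What is the consistency strength of \textsf{CH} together with the existence of a measure algebra that forces that there are no \textsf{P}-points?
\end{problem}

\end{document}
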